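# Verlinde formula for Hilbert schemes of points and topological expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth projective surface and every rank, we compute the generating series of the Verlinde numbers, and of the top Chern and Segre numbers of tautological bundles, on the Hilbert schemes of points. The factor governed by $K^2$ was the missing one, and our formula for it proves a conjecture of Göttsche and Mellit. These results are special cases of one closed formula for arbitrary multiplicative classes of tautological bundles, in cohomology and in $K$-theory. The proof expands the Nazarov–Sklyanin operators into lattice paths with height marks and pairs of equal and opposite jumps. A surface detects only the terms of Euler genus at most two, and the missing factor comes from the Klein bottle term.

## 1. Introduction

### 1.1. Overview

Let $S$ be a smooth complex projective surface with canonical class $K$, and let $S^{[n]}$ be its Hilbert scheme of $n$ points. A class $\alpha\in K^0(S)$ induces a tautological class $\alpha^{[n]}$. For a vector bundle, its fiber at a subscheme is the space of sections over that subscheme. Put $E=\det\mathcal O^{[n]}$ and, for a line bundle $L$, put $L_{(n)}=\det L^{[n]}\otimes E^{-1}$.

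Two families of invariants have been studied most. The numbers $\int_{S^{[n]}}c(\alpha^{[n]})$, which become Segre numbers under $\alpha\mapsto-\alpha$, arise in counting secant spaces. The Verlinde numbers $\chi(S^{[n]},L_{(n)}\otimes E^r)$ are surface analogues of the dimensions of spaces of theta functions on curves. Ellingsrud, Göttsche and Lehn [EGL] proved that
$$
\sum_{n\ge0}q^n\chi(S^{[n]},L_{(n)}\otimes E^r)=B_1^{\chi(L)}B_2^{\chi(\mathcal O_S)/2}B_3^{LK-K^2/2}B_4^{K^2},
$$
with series $B_i(q)$ depending only on $r$, and they found $B_1$ and $B_2$.

Lehn [L] conjectured the Segre series of a line bundle, and his formula was proved by Marian–Oprea–Pandharipande [MOP1] and Voisin [V]. The Segre series in any rank on $K$-trivial surfaces, and in rank two on all surfaces, were found in [MOP2]. Göttsche and Mellit [GM] then proved the Segre–Verlinde correspondence predicted in [J, MOP1] and computed $B_3$. This solved both problems when $K^2=0$. For $B_4$ they proposed an algebraic formula as a conjecture. To our knowledge, it had been established only for $|r|\le3$.

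We prove this formula for all $r$. The starting point comes from Xu's work [Xu] on the soft edge of Jack processes. There the Nazarov–Sklyanin operators [NS] are expanded into nonnegative paths with two decorations: height marks, of weight $b$, and pairs of equal and opposite jumps, of weight $1+b$. Cumulants select connected configurations, and the Euler genus is the number of marks plus twice the number of cycles formed by the pairs. Path expansions of this kind go back to Moll [Mo].

We make the pair weight an independent variable $\hbar$. On a surface, $b$ becomes $K$ and $\hbar$ becomes $-c_2(S)$. For reasons of dimension, only four terms of the expansion survive.

| Term | Weight | Numbers that it multiplies |
|---|---|---|
| sphere | $1$ | $\mathrm{ch}_2(\alpha)$, $c_1(\alpha)^2$ |
| projective plane | $b$ | $c_1(\alpha)K$ |
| torus | $\hbar$ | $c_2(S)$ |
| Klein bottle | $b^2$ | $K^2$ |

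We sum these terms, for an arbitrary potential, using Nekrasov's loop equation [N, BGG].

Several parts of the argument have precedents. The reduction to four coefficients of a local free energy is used in [GNY, GM]. The sphere term is the limit shape solution of Marshakov–Nekrasov [MN]. For continuous $\beta$-ensembles, Zabrodin–Wiegmann [ZW] and Chekhov [C] expressed the term of order $b^2$ through a Dirichlet form, which suggested the shape of our answer. The main new step is its exact evaluation for partitions, including the contribution of the two edges.

### 1.2. The Fourier functional and the main result

Fix $\tau\in\{0,1\}$, corresponding to cohomology and $K$-theory. Put $X=x$ if $\tau=0$ and $X=e^x-1$ if $\tau=1$. Under the substitution
$$
X=a+R(w+w^{-1}),
$$
each $f\in\mathbb Q[[x]]$ becomes $\sum_{j\in\mathbb Z}f_jw^j$, with $f_j=f_{-j}\in R^{|j|}\mathbb Q[[a,R^2]]$. Define
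$$
f_\pm=\sum_{j\ge1}f_jw^{\pm j},\qquad \tilde f=f_+-f_-,\qquad f^\circ=f|_{w=1}+f|_{w=-1},\qquad (f,g)=\sum_{j\ge1}jf_jg_j .
$$
Given $U\in x\mathbb Q[[x]]$, set $V=U+\tau x$. The equations
$$
R^2=ze^{V_0},\qquad x_0=(x,V)\tag{1.1}
$$
determine $a,R^2\in z\mathbb Q[[z]]$. Put
$$
M=\frac{we^{-\tilde V/2}-w^{-1}e^{\tilde V/2}}{w-w^{-1}},\qquad m=\log M-\frac{\tau x}2,\qquad \Delta=M|_{w=1}M|_{w=-1},\qquad P=U_0-(U,V).
$$
The series $M=1+O(R)$ is invariant under $w\mapsto1/w$, so the notation above also applies to $m$.

Now take classes $\alpha_1,\dots,\alpha_p\in K^0(S)$ and series $\varphi^1,\dots,\varphi^p\in x\mathbb Q[[x]]$. Let $\Phi_i$ be the multiplicative class whose value on a line bundle with first Chern class $x$ is $\exp\varphi^i(x)$. Put
$$
U=\sum_i\operatorname{rk}(\alpha_i)\varphi^i,\qquad g=\sum_ic_1(\alpha_i)\varphi^i,\qquad h=\sum_i\mathrm{ch}_2(\alpha_i)\varphi^i,
$$
and
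$$
\mathcal Z(q)=\sum_{n\ge0}q^n\int_{S^{[n]}}\hat A(S^{[n]})^\tau\prod_{i=1}^p\Phi_i(\alpha_i^{[n]}).
$$

**Theorem 1.1 (Tautological integrals).** *With $z=-q$,*
$$
\begin{aligned}
-\log\mathcal Z={}&\int_S\Big\{h_0-(h,V)+\tfrac12(g,g)+K\big(\tfrac14g^\circ-g_0-(g,m)\big)\Big\}\\
&+\tfrac12\chi(\mathcal O_S)\big(\log\Delta+V_0+P-\tau x^\circ\big)\\
&+K^2\Big(m_0+\tfrac12(m,m)-\tfrac14\log\Delta+\tfrac18\big(V_0-P+\tau x^\circ\big)\Big).
\end{aligned}
$$

At each order in $q$, both sides are polynomials in the coefficients of the $\varphi^i$. For $\tau=0$, the theorem therefore determines every integral of a polynomial in the Chern classes of the $\alpha_i^{[n]}$. For $\tau=1$, by Riemann–Roch, it determines the Euler characteristics of all tensor products of their exterior and symmetric powers.

### 1.3. The Verlinde and Segre series

**Theorem 1.2.** *For each $r\in\mathbb Z$ there are series $B_3,B_4\in1+y\mathbb Q[[y]]$ with the following properties. If $q=-y(1-y)^{r^2-1}$, then*
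$$
\sum_nq^n\chi(S^{[n]},L_{(n)}\otimes E^r)=(1-y)^{\chi(L)}\left(\frac{(1-y)^{r^2}}{1-r^2y}\right)^{\chi(\mathcal O_S)/2}B_3^{LK-K^2/2}B_4^{K^2}.
$$
*If $\alpha$ has rank $r+1$ and $q=-y(1-ry)^{r-1}$, then*
$$
\begin{aligned}
\sum_nq^n\int_{S^{[n]}}c(\alpha^{[n]})={}&\left(\frac{(1-y)^{r+1}}{1-ry}\right)^{c_2(\alpha)}\left(\frac{1-ry}{(1-y)^r}\right)^{\chi(\det\alpha)}\\
&\times\left(\frac{(1-ry)^{2r}}{(1-y)^{r^2}(1-r^2y)}\right)^{\chi(\mathcal O_S)/2}B_3^{c_1(\alpha)K-K^2/2}B_4^{K^2}.
\end{aligned}
$$
*For $r=0,1$ we have $B_3=B_4=1$. Replacing $r$ by $-r$ inverts $B_3$ and fixes $B_4$.*

Theorem 1.2 is known from [EGL, MOP2, GM]. We recover it from Theorem 1.1, together with the following evaluation.

**Theorem 1.3 (The Göttsche–Mellit conjecture).** *Let $r\ge2$, and let $\zeta_1,\dots,\zeta_{r-1}$ be the roots of $\zeta^{r-1}(1-\zeta)^2=y(1-\zeta^r)^2$ that tend to $0$ with $y$. Then*
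$$
B_3^2=\frac{(-1)^ry}{(1-y)^r\prod_i\zeta_i},\tag{1.2}
$$
$$
\boxed{\;(B_4B_3^r)^8=\frac{(1-r^2y)^3}{(1-y)^{3r^2}}\prod_{i,j}(1-\zeta_i\zeta_j)^2\prod_{i\ne j}(1-\zeta_i^r\zeta_j^r)^2.\;}\tag{1.3}
$$
*In particular, the Verlinde and Segre series are algebraic for every surface and every rank.*

Formula (1.2) is the theorem of [GM], and (1.3) is their conjecture. For $r=2$ it gives
$$
B_4=(1-y)^{1/2}(1-4y)^{1/2}\left(\frac{1+\sqrt{1-4y}}2\right)^{-5/2},
$$
in agreement with Lehn's formula.

### 1.4. Further directions

The expansion of Section 3 remains valid when $\hat A$ is replaced by any multiplicative class of the tangent bundle. Our summation uses the form of the loop equation in the two cases above, and we do not treat other classes. Moduli spaces of sheaves of higher rank would require a version for tuples of partitions.

Section 2 recalls the fixed point data, the Nazarov–Sklyanin operators and the loop equation. Section 3 derives the path expansion and passes to a projective surface. Section 4 sums the four terms and proves Theorem 1.1. Section 5 proves Theorems 1.2 and 1.3.

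## 2. Preliminaries

Let $\varepsilon_1,\varepsilon_2$ be indeterminates, and put
$$
b=\varepsilon_1+\varepsilon_2,\qquad\hbar=-\varepsilon_1\varepsilon_2,\qquad\vartheta(x)=Xe^{-\tau x/2}.
$$
Thus $\vartheta(x)$ is $x$ or $2\sinh(x/2)$. We give $\varepsilon_1,\varepsilon_2$ degree one and $z$ degree two.

### 2.1. Fixed points and the Jack–Plancherel measure

The box in column $i\ge0$ and row $j\ge0$ of a partition $\lambda$ has content $c=i\varepsilon_1+j\varepsilon_2$. Let a torus act on the coordinate functions of $\mathbb C^2$ with weights $\varepsilon_1,\varepsilon_2$. Its fixed points on the Hilbert schemes are indexed by partitions. At $\lambda$, the bundle $\mathcal O^{[n]}$ has character $\mathsf V_\lambda=\sum_\square e^c$, and the tangent space has character
$$
\mathsf T_\lambda=\mathsf V_\lambda+e^{-b}\big(\mathsf V_\lambda^*-(1-e^{\varepsilon_1})(1-e^{\varepsilon_2})\mathsf V_\lambda\mathsf V_\lambda^*\big)
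=\sum_\square\big(e^{\mathsf l\varepsilon_2-(\mathsf a+1)\varepsilon_1}+e^{\mathsf a\varepsilon_1-(\mathsf l+1)\varepsilon_2}\big).\tag{2.1}
$$
Here $\mathsf a,\mathsf l$ are the arm and leg, and $*$ negates the weights; see [NY].

Put $j_\lambda^\tau=(-1)^{|\lambda|}\prod_\nu\vartheta(\nu)$, where $\nu$ runs over the tangent weights, and define
$$
Z(z;U)=\sum_\lambda\frac{z^{|\lambda|}}{j^\tau_\lambda}\exp\sum_{\square\in\lambda}U(c).
$$
Each coefficient of $z$ is expanded by increasing degree in $\varepsilon$. We write $\langle\cdot\rangle$ for the normalized average with these weights. For $\tau=0$ and $U=0$ this is the Poissonized Jack–Plancherel average, denoted by $\mathbb E$.

The basic observable is
$$
Y_\lambda(x)=\vartheta(x)\prod_{\square\in\lambda}\frac{\vartheta(x-c-\varepsilon_1)\vartheta(x-c-\varepsilon_2)}{\vartheta(x-c)\vartheta(x-c-b)}.
$$
For a series $W$, put $\pi_W(\lambda)=\hbar\sum_\square W(c)$, and abbreviate $\pi_j=\pi_{x^j}$. Let $\mathcal A=\mathbb Q[b,\hbar][\pi_0,\pi_1,\dots]$, graded by $\deg\pi_j=j+2$.

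### 2.2. Nazarov–Sklyanin operators

In this subsection $\tau=0$. Write $1/Y_\lambda(x)=\sum_kG_k(\lambda)x^{-k-1}$. Since
$$
\frac{Y_\lambda(x)}x=\prod_\square\left(1-\frac\hbar{(x-c)(x-c-b)}\right),
$$
the difference $G_{j+2}-(j+1)\pi_j$ is a polynomial in $b,\hbar,\pi_0,\dots,\pi_{j-1}$. Hence $\mathcal A=\mathbb Q[b,\hbar][G_2,G_3,\dots]$.

On polynomials in $p_1,p_2,\dots$, define $p_0=0$, $p_{-d}=\hbar d\,\partial/\partial p_d$, and the matrix
$$
\mathsf L_{ij}=jb\,\mathbf 1_{\{i=j\}}+p_{j-i},\qquad i,j\ge0.
$$
Let $J_\lambda$ be the Jack function with parameter $\varepsilon_1$, normalized so that $p_1^{|\lambda|}$ has coefficient one.

**Theorem 2.1** ([NS]; [Ma, Chapter VI, §10]). *For $\varepsilon_2=-1$,*
$$
(\mathsf L^k)_{00}J_\lambda=G_k(\lambda)J_\lambda,\qquad\sum_\lambda\frac{z^{|\lambda|}J_\lambda}{j^0_\lambda}=\exp(zp_1/\hbar).
$$

The second identity is a specialization of the Cauchy identity.

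### 2.3. The loop equation

Call a series *regular* if it contains no negative powers of $x$. The next identity is due to Nekrasov [N].

**Lemma 2.2.** *Let $U$ be a polynomial. After expansion in $z$ and $\varepsilon$ at fixed $x$, the series*
$$
\langle Y_\lambda(x+b)\rangle+ze^{U(x)}\langle1/Y_\lambda(x)\rangle
$$
*is regular.*

*Proof.* Take $\varepsilon$ small and generic. The function $Y_\lambda(x)$ is the product of $\vartheta(x-\nu)^{\pm1}$ over the signed weights of
$$
\mathsf E_\lambda=1-(1-e^{\varepsilon_1})(1-e^{\varepsilon_2})\mathsf V_\lambda=\sum_{\text{addable}}e^c-\sum_{\text{removable}}e^{c+b}.
$$
So in $|x|<2$ the poles of $1/Y_\lambda(x)$ and $Y_\lambda(x+b)$ are simple. They lie at the addable and removable contents, respectively.

Let $\mu$ be obtained from $\lambda$ by adding a box of content $c$. By (2.1),
$$
\mathsf T_\mu-\mathsf T_\lambda=e^c\mathsf E_\lambda^*+e^{-c-b}\mathsf E_\mu.
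$$
The zero weight has multiplicity $1$ in the first summand and $-1$ in the second. The rest of the second summand has rank two, so negating its weights produces no sign. Taking products of $\vartheta$ gives
$$
j_\mu^\tau/j_\lambda^\tau=-Y_\lambda'(c)\operatorname{Res}_{x=c}Y_\mu(x+b).
$$
Thus the residue at $c$ contributed by $\mu$ to the first average cancels the one contributed by $\lambda$ to the second. Each coefficient of $z$ is therefore holomorphic in $|x|<2$. Its integrals against $x^k$, $k\ge0$, over $|x|=1$ vanish, and we expand these identities in $\varepsilon$. ∎

## 3. Combinatorial expansion

### 3.1. The decorated-path expansion

A *decorated configuration* of type $(k_1,\dots,k_n)$ consists of $n$ nonnegative integer paths from $0$ to $0$, of lengths $k_1,\dots,k_n$, placed one after another, and a set of disjoint pairs of steps. Each pair joins a step $-d$ to a later step $+d$, with $d\ge1$, and has weight $\hbar d$. The unpaired steps are of three kinds:

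1. a step $+1$, of weight $1$;
2. a step $-1$, of weight $z$;
3. a horizontal step at height $i$, of weight $bi$, called a height mark.

The weight of a configuration is the product of these factors. The following is the expansion of [Xu, §3.1] for our specialization.

**Lemma 3.1.** *The moment $\mathbb E[G_{k_1}\cdots G_{k_n}]$ is the total weight of the configurations of type $(k_1,\dots,k_n)$. If $A_1,\dots,A_n\in\mathcal A$ are homogeneous, their joint cumulant $\kappa_n$ under $\mathbb E$ lies in $\hbar^{n-1}\mathbb Q[z,b,\hbar]$ and is homogeneous of degree $\sum_i\deg A_i$.*

*Proof.* There are finitely many configurations of each type. Unpaired steps $+1$ and $-1$ occur equally often, so each weight has degree $\sum k_i$. By homogeneity we may assume $\varepsilon_2=-1$.

Apply $\prod_i(\mathsf L^{k_i})_{00}$ to $\exp(zp_1/\hbar)$ and evaluate at $p=(1,0,0,\dots)$. By Theorem 2.1 the result is $\exp(z/\hbar)\,\mathbb E[\prod_iG_{k_i}]$. On the other hand, the matrix indices trace nonnegative paths. A derivative $p_{-d}$ either removes a factor $p_d$ to its right, which creates a pair, or acts on the exponential, which requires $d=1$ and gives $z$. A surviving factor $p_d$ evaluates to $\mathbf 1_{\{d=1\}}$. This proves the moment formula.

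By multilinearity, assume that each $A_i$ is a monomial in the $G_k$. Group the paths according to these monomials, and regard the pairs as edges of a multigraph on $\{1,\dots,n\}$. Weights factor over connected components, so $\kappa_n$ is the sum over connected configurations. These have at least $n-1$ pairs. ∎

Write $\nabla_W$ for the derivative with respect to $U$ in the direction $W$. A constant term in $U$ rescales $z$, so $\nabla_1=z\partial_z$.

**Proposition 3.2 (Topological expansion).** *Let $U(0)=0$. Then $F=\hbar\log Z$ belongs to $\mathbb Q[[z,b,\hbar]]$, and each coefficient is a polynomial in finitely many coefficients of $U$. For homogeneous $A_1,\dots,A_n\in\mathcal A$, the joint cumulant under $\langle\cdot\rangle$ lies in $\hbar^{n-1}\mathbb Q[[z,b,\hbar]]$ and has no terms of degree below $\sum_i\deg A_i$. Moreover,*
$$
\nabla_WF=\langle\pi_W\rangle,\qquad\nabla_W\nabla_{W'}F=\hbar^{-1}\operatorname{Cov}(\pi_W,\pi_{W'}).
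$$

*Proof.* The homogeneous components of $\hbar\mathsf V_\lambda$ lie in $\mathcal A$, and $(1-e^{\varepsilon_1})(1-e^{\varepsilon_2})/\hbar\in\mathbb Q[[b,\hbar]]$. By (2.1), $\hbar\sum_\nu\nu^d\in\mathcal A$ for every $d$. Thus the weights of $Z$ are the Jack–Plancherel weights multiplied by $\exp(A/\hbar)$, where
$$
A=\pi_U+\hbar\sum_\nu\log\frac\nu{\vartheta(\nu)}
$$
is a series of elements of $\mathcal A$ of degree at least three. The moment–cumulant relation gives
$$
F=z+\sum_{l\ge1}\frac{\hbar^{1-l}}{l!}\kappa_l(A,\dots,A).
$$
Similarly, the cumulant of $A_1,\dots,A_n$ under $\langle\cdot\rangle$ is
$$
\sum_{l\ge0}\frac{\hbar^{-l}}{l!}\kappa_{n+l}(A_1,\dots,A_n,A,\dots,A).
$$
By Lemma 3.1 the terms have the asserted divisibility. Their degrees are at least $l+2$ and $l+\sum_i\deg A_i$, respectively, so both sums converge formally. The last two identities follow by differentiating $\log Z$. ∎

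We write
$$
F=F_0+bF_1+b^2F_2+\hbar F_\hbar+\cdots,
$$
omitting terms of degree at least three in $b,\hbar$.

### 3.2. Passage to a projective surface

**Proposition 3.3.** *For $z=-q$,*
$$
-\log\mathcal Z=\int_S\Big\{\nabla_{h''}F_0+\tfrac12\nabla_{g'}^2F_0+K\nabla_{g'}F_1+K^2F_2-c_2(S)F_\hbar\Big\}.
$$

*Proof.* Suppose first that $S$ is toric and the $\alpha_i$ are integer combinations of equivariant line bundles. Localization on $S^{[n]}$ expresses the equivariant version of $\mathcal Z$ as $\prod_sZ(-q;U_s)$, over the fixed points $s\in S$. Here
$$
U_s(x)=\sum_i\sum_\nu\pm\varphi^i(x+\nu)=U+g'|_s+h''|_s+O(\varepsilon^3),
$$
where $\nu$ runs over the signed weights of $\alpha_i$ at $s$.

At $s$ we have $b=K|_s$ and $\hbar=-c_2(S)|_s$. By Proposition 3.2, $F(-q;U_s)$ is the restriction to $s$ of a power series in equivariant characteristic classes. By localization on $S$, the sum $\sum_sF/\hbar$ is minus the equivariant integral of this series. The nonequivariant limit selects its part of degree two, which gives the formula.

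For general $S$ we use [EGL, Theorem 4.1]. It states that, for fixed ranks, every integral of a polynomial in the Chern classes of $T_{S^{[n]}}$ and the $\alpha_i^{[n]}$ is a universal polynomial in
$$
K^2,\quad c_2(S),\quad c_1(\alpha_i)K,\quad c_1(\alpha_i)c_1(\alpha_j),\quad c_2(\alpha_i).
$$
Disconnected surfaces are allowed. The vectors of these numbers coming from $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$ span the whole space. Indeed, on $\mathbb P^2$ the classes $c_1(\alpha_i)$ and $c_2(\alpha_i)$ can be chosen freely, and $(K^2,c_2(S))$ takes the independent values $(9,3)$ and $(8,4)$. Disjoint unions of these surfaces therefore give a Zariski dense set of vectors. Both sides of the formula are additive under disjoint union, so they agree on this set, and hence everywhere. ∎

## 4. Summation of the terms of low genus

**Proposition 4.1.** *For $g,h\in x\mathbb Q[[x]]$,*
$$
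\nabla_{h''}F_0=h_0-(h,V),\qquad\nabla_{g'}\nabla_{h'}F_0=(g,h),\tag{4.1}
$$
$$
\nabla_{g'}F_1=\tfrac14g^\circ-g_0-(g,m),\tag{4.2}
$$
$$
F_\hbar=-\tfrac1{24}\big(\log\Delta+V_0+P-\tau x^\circ\big),\tag{4.3}
$$
$$
F_2=m_0+\tfrac12(m,m)-\tfrac5{24}\log\Delta+\tfrac1{12}\big(2V_0-P+\tau x^\circ\big).\tag{4.4}
$$

Theorem 1.1 follows from Propositions 3.3 and 4.1 and Noether's formula $c_2(S)=12\chi(\mathcal O_S)-K^2$. In proving Proposition 4.1 we may assume that $U,g,h$ are polynomials, by Proposition 3.2.

### 4.1. Expansion of the loop equation

Primes denote derivatives in $x$, and $\operatorname{Res}$ is the coefficient of $x^{-1}$. Let
$$
\mathcal D=\{p(1/X)':p\text{ a polynomial}\}.
$$
The function $(\log\vartheta)'=1/X+\tau/2$ has all its derivatives in $\mathcal D$. We use three elementary facts.

* **(D1)** A nonzero element of $\mathcal D$ has a pole of order at least two at $x=0$.
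* **(D2)** If $f\in\mathcal D$ and $p$ is a polynomial, then $\operatorname{Res}p(1/X)f=0$.
* **(D3)** A polynomial in $1/X$ without constant term lies in $\mathcal D$ if its residue vanishes.

Put $\ell(x)=\log Y_\lambda(x+b/2)$ and $\varepsilon_-=(\varepsilon_1-\varepsilon_2)/2$, so that $\varepsilon_-^2=b^2/4+\hbar$. Taylor expansion gives
$$
\ell(x)=\log\vartheta(x+b/2)+\sum_{d\ge2}\frac{(-1)^d\Theta_d}{d!}(\log\vartheta)^{(d)}(x),\tag{4.5}
$$
where
$$
\Theta_d=\sum_\square\big[(c+\varepsilon_-)^d+(c-\varepsilon_-)^d-(c+b/2)^d-(c-b/2)^d\big]\in\mathcal A.
$$
We have $\Theta_2=2\pi_0$ and $\Theta_d\equiv d(d-1)\pi_{d-2}$ modulo $(b^2,\hbar)$. Consequently,
$$
\nabla_{g'}F\equiv-\operatorname{Res}\,g\,\big(\langle\ell\rangle-\log\vartheta(x+b/2)\big)\pmod{b^2,\hbar},\tag{4.6}
$$
and this is an exact equality for $g=x$.

By Proposition 3.2 we can write
$$
\langle\ell\rangle=\ell_0+b\ell_1+b^2\ell_2+\hbar\ell_\hbar+\cdots,\qquad\operatorname{Var}\ell(x)=\hbar\mathcal C+\cdots,
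$$
and all higher cumulants are divisible by $\hbar^2$. The series $\ell_0-\log\vartheta$, $\ell_1-\frac12(\log\vartheta)'$, $\ell_2$ and $\ell_\hbar$ lie in $\mathcal D[[z]]$. The first of them vanishes at $z=0$. Put
$$
\delta=\ell_0-\tfrac12(\log z+U),\qquad\eta=\ell_2+\tfrac18\ell_0''.
$$
Divide the series of Lemma 2.2 by $2\sqrt z\exp(U/2+bU'/4)$. Up to degree two in $b,\hbar$, the result is
$$
\exp\big(\tfrac b2\delta'+\tfrac{b^2}2\ell_1'+\tfrac\hbar2\mathcal C\big)\cosh\big(\delta+b\ell_1+b^2\eta+\hbar\ell_\hbar\big).
$$
Hence $\cosh\delta$ and the following series are regular:
$$
\ell_1\sinh\delta+\tfrac12\delta'\cosh\delta,\tag{4.7}
$$
$$
\ell_\hbar\sinh\delta+\tfrac12\mathcal C\cosh\delta,\tag{4.8}
$$
$$
\big(\eta+\tfrac12\delta'\ell_1\big)\sinh\delta+\big(\tfrac12\ell_1^2+\tfrac12\ell_1'+\tfrac18\delta'^2\big)\cosh\delta.\tag{4.9}
$$

These conditions have unique solutions of the stated form. Indeed, the $z^n$ coefficient of $\ell_0$ enters the $z^n$ coefficient of $e^{\ell_0}+ze^{U-\ell_0}$ multiplied by $\vartheta$. By (D1) and induction, regularity of $\cosh\delta$ determines $\ell_0$. Likewise $2\sqrt z\,e^{U/2}\sinh\delta=\vartheta+O(z)$, so an element $f\in\mathcal D[[z]]$ with $f\sinh\delta$ regular must vanish.

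We solve the equations in the variable $w$. The solutions $a,R^2$ of (1.1) are holomorphic near $z=0$. For small $z>0$, the disc $|X|\le\frac12$ corresponds to an annulus $\mathbb A$ around $|w|=1$. Call a function *even* or *odd* according to its behavior under $w\mapsto1/w$. Even holomorphic functions on $\mathbb A$ are holomorphic functions of $X$ on the disc.

Near the circle $|X|=\frac12$ we use the branch $|w|>1$. There
$$
Rw=\tfrac12\Big(X-a+\sqrt{(X-a)^2-4R^2}\Big)
$$
is holomorphic in $z$, so the functions below can be expanded as formal series. Even holomorphic functions give regular series. The coefficients of $f_-$ and of $\log(Rw/X)$ are polynomials in $1/X$ without constant term. As $z\to0$, we have $M\to e^{-V/2}$ uniformly on the circle, and hence on the disc. Thus $M$ has no zeros on $\mathbb A$.

Put $\partial=w\partial_w$, and let $[f]$ be the integral of $f\,dw/(2\pi iw)$ over a circle just outside $|w|=1$. Then $\operatorname{Res}f=[f\,\partial x]$. If $f$ is odd and its only poles in $\mathbb A$ are at $\pm1$, then reflection of the contour gives
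$$
[f]=\tfrac12\sum_\pm\operatorname*{res}_{t=0}f(\pm e^t).\tag{4.10}
$$

### 4.2. The sphere and the projective plane

We claim that
$$
\ell_0=\log(Rw)+V_--\tau x/2,\qquad\delta=\log w-\tilde V/2.
$$
The second expression follows from the first and (1.1), and it makes $\cosh\delta$ even. For this candidate and $h(0)=0$,
$$
-\operatorname{Res}h'(\ell_0-\log\vartheta)=[h\,\partial\ell_0]=h_0-(h,V).
$$
Taking $h=x$ and using (1.1) and (D3), we find that $\ell_0-\log\vartheta=\log(Rw/X)+V_-$ lies in $\mathcal D[[z]]$. Uniqueness proves the claim, and (4.6) gives the first formula in (4.1). Note that
$$
\sinh\delta=\tfrac12M(w-w^{-1}),\qquad e^{\tau x}\partial x=R(w-w^{-1}).
$$
Thus $\sinh\delta/\partial x$ is even and holomorphic.

Differentiating $\cosh\delta$ shows that $(\nabla_{g'}\ell_0-g'/2)\sinh\delta$ is regular. The series $(g_-)'\in\mathcal D[[z]]$ has the same property, because $(g_-)'-g'/2=-\partial\tilde g/(2\partial x)$ and $\partial\tilde g$ is even. Therefore
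$$
\nabla_{g'}\ell_0=(g_-)'.\tag{4.11}
$$
By (4.6), $\nabla_{g'}\nabla_{h'}F_0=-[h\,\partial g_-]=(g,h)$, which completes (4.1).

Next put
$$
\omega=\frac{w^2+1}{w^2-1},\qquad\sigma=\partial\delta\,\coth\delta=\omega+\partial m+\tfrac\tau2\partial x,\qquad\Omega=1+\tfrac12\partial\tilde m.
$$
We claim that $u:=\ell_1\,\partial x$ is given by
$$
u=\Omega-\tfrac12\sigma=1-\tfrac12\omega-\partial m_--\tfrac\tau4\partial x.\tag{4.12}
$$
For this candidate, (4.7) equals $\Omega\sinh\delta/\partial x$, which is even and holomorphic. Also,
$$
\ell_1-\tfrac12(\log\vartheta)'=\big(\tfrac12\log(Rw/X)-\tfrac12\log(1-w^{-2})-m_-\big)'\in\mathcal D[[z]].
$$
Uniqueness proves (4.12). Now (4.6) gives $\nabla_{g'}F_1=-[gu]$. By (4.10), $[g\omega]=g^\circ/2$ and $[g\,\partial x]=0$. This proves (4.2).

### 4.3. The two edges

Let $D=z\partial_z$ at fixed $w$, and put
$$
v=\frac{Dx}{\partial x}=\frac{DX}{\partial X},\qquad s=\frac{\tilde x}{\partial x}.
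$$
The function $s$ is even and holomorphic on $\mathbb A$. The function $v$ is odd and rational, with at most simple poles at $\pm1$, and
$$
v(\infty)=D\log R=\tfrac12(1+DV_0).
$$
By (4.11) with $g=x$, the derivative $z\partial_z\delta$ at fixed $x$ is $-\tilde x'/2$. Hence
$$
D\delta=-\frac{\partial\tilde x}{2\,\partial x}+v\,\partial\delta.\tag{4.13}
$$

Write $w=\pm e^t$, and discard the constant $i\pi$ in $\delta$ at $w=-1$. Expand
$$
\delta=M_*t(1+\gamma t^2+\cdots),\qquad\partial x=x_*t(1+\beta t^2+\cdots),
$$
$$
s=s_0+s_2t^2+\cdots,\qquad v=v_{-1}t^{-1}+v_1t+\cdots.
$$
All coefficients depend on the sign. Here $M_*$ and $x_*$ are the values of $M$ and $\pm2Re^{-\tau x}$ at $w=\pm1$.

**Lemma 4.2.** *At each edge,*
$$
v_{-1}=\frac{s_0}{2M_*},\qquad D\log M_*=v_1+\frac{3s_0\gamma-3s_2-2s_0\beta}{2M_*},\qquad D\log x_*=2v_1+\frac{s_0\beta}{M_*}.
$$
*Summing over the two edges,*
$$
\sum_\pm\big(v_1-\tfrac13v_{-1}\big)=0,\qquad\sum_\pm D\log x_*=1+D(V_0-\tau x^\circ),\qquad\sum_\pm s_0M_*=2-2DP.
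$$

*Proof.* We have
$$
\frac{\partial\tilde x}{\partial x}=\partial s+s\frac{\partial^2x}{\partial x}=\frac{s_0}t+(3s_2+2s_0\beta)t+\cdots.
$$
The first two identities are the coefficients of $t^{-1}$ and $t$ in (4.13). The third is the coefficient of $t^2$ in $Dx=v\,\partial x$.

The function $v$ is a linear combination of $(w+1)/(w-1)$ and its reciprocal. At the two edges these become $\coth(t/2)$ and $\tanh(t/2)$, in either order, which proves the first sum. The second follows from the value of $x_*$. For the third, (4.10) and (D2) give
$$
\tfrac12\sum_\pm s_0M_*=\operatorname{Res}\tilde x'\delta'=\operatorname{Res}\big(1-2(x_-)'\big)\big(\ell_0'-\tfrac12U'\big)=1-(x,U').
$$
By (4.1), $P=\nabla_{U''}F_0$ and $DP=(x,U')$. ∎

Since $x-\tilde x=x_0+2x_-$, property (D2) also gives
$$
\operatorname{Res}xf=\operatorname{Res}\tilde xf,\qquad f\in\mathcal D[[z]].\tag{4.14}
$$
Moreover, $\tilde x/\sinh\delta$ is even and holomorphic. Multiplying (4.8) or (4.9) by it therefore produces a series with zero residue. We will use the expansions
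$$
\sigma=\frac1t+\Big(2\gamma+\frac{M_*^2}3\Big)t+\cdots,\qquad
s\coth\delta=\frac1{M_*}\Big(\frac{s_0}t+\Big(s_2-s_0\gamma+\frac{s_0M_*^2}3\Big)t+\cdots\Big).\tag{4.15}
$$

### 4.4. The torus

By (4.5), (4.1) and Proposition 3.2, $\mathcal C=(f,f)$, where $f$ is the function of $c$ given by
$$
f(c)=(\log\vartheta)'(x-c)=\frac{e^{\tau x}}{X(x)-X(c)}-\frac\tau2.
$$
Its Fourier coefficients are $f_j=w^{-j}/\partial x$ for $j\ge1$. Thus $\mathcal C=(\partial x)^{-2}(w-w^{-1})^{-2}$. Equations (4.6), (4.14) and (4.8) now give
$$
DF_\hbar=-\operatorname{Res}\tilde x\ell_\hbar=\left[\frac{s\coth\delta}{2(w-w^{-1})^2}\right].
$$
The integrand is odd. By (4.15) and Lemma 4.2, its residue at an edge is
$$
\frac{s_0M_*}{24}+\frac{s_2-s_0\gamma-s_0/3}{8M_*}
=\frac{s_0M_*}{24}-\frac{D\log(M_*x_*)}{12}+\frac14\Big(v_1-\frac{v_{-1}}3\Big).
$$
Summing by (4.10) and Lemma 4.2 gives the $D$-derivative of (4.3). Both sides of (4.3) vanish at $z=0$, so (4.3) follows.

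### 4.5. The Klein bottle

The coefficient of $b^2$ in (4.6), with $g=x$, gives $DF_2=-\operatorname{Res}x\ell_2-\frac18$. Since $\operatorname{Res}x\ell_0''=-1$, this says $DF_2+\frac14=-\operatorname{Res}x\eta$. By (4.14) and (4.9),
$$
DF_2+\tfrac14=\left[s\left\{\tfrac12u\,\partial\delta+\Big(\tfrac12u^2+\tfrac12\partial u-\tfrac12\frac{\partial^2x}{\partial x}u+\tfrac18(\partial\delta)^2\Big)\coth\delta\right\}\right].\tag{4.16}
$$
Substitute $u=\Omega-\sigma/2$.

*Step 1: terms linear in $\Omega$.* Integrate the term containing $\partial\Omega$ by parts, and use $1-\coth^2\delta+\sinh^{-2}\delta=0$. The linear terms sum to
$$
-\tfrac12\Big[\Omega\,\frac{\partial\tilde x}{\partial x}\coth\delta\Big]=\big[\Omega(D\log M-v\sigma)\big]=[\Omega\,Dm]+\tfrac\tau2[\Omega\,Dx]-[v\Omega\sigma],
$$
where we used (4.13) and $D\log M=\coth\delta\,D\delta$. From the Fourier series of $\Omega$,
$$
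[\Omega\,Dm]=D\big(m_0+\tfrac12(m,m)\big).
$$

Write $-\Omega\sigma=u^2-\Omega^2-\sigma^2/4$. By (4.12), the function $\hat u=u+\tau\partial x/4$ is holomorphic in $|w|>1$ and equals $\frac12$ at infinity. Since $[Dx\,\partial x]=0$ by (4.10), we obtain
$$
[vu^2]=\tfrac14v(\infty)-\tfrac\tau2[\hat u\,Dx],\qquad\tfrac\tau2[(\Omega-\hat u)Dx]=\tfrac\tau4[\sigma\,Dx]=\tfrac\tau8Dx^\circ.
$$
Hence the linear terms equal
$$
D\big(m_0+\tfrac12(m,m)\big)+\tfrac18(1+DV_0+\tau Dx^\circ)-[v\Omega^2]-\tfrac14[v\sigma^2].\tag{4.17}
$$

*Step 2: terms quadratic in $\Omega$.* These now combine to $[(\frac12s\coth\delta-v)\Omega^2]$. The integrand is odd, and it has no poles because $v_{-1}=s_0/(2M_*)$. Its contribution is zero.

*Step 3: the remaining terms.* They form $[T]$, where
$$
T=-\tfrac14v\sigma^2-\tfrac14s\sigma\,\partial\delta+s\coth\delta\Big(\tfrac18\sigma^2-\tfrac14\partial\sigma+\tfrac14\frac{\partial^2x}{\partial x}\sigma+\tfrac18(\partial\delta)^2\Big)
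$$
is odd. Put $\sigma_1=2\gamma+M_*^2/3$. At an edge, the first two summands have residues $-s_0\sigma_1/(4M_*)-v_1/4$ and $-s_0M_*/4$. The last parenthesis equals
$$
\frac5{8t^2}+\frac{\sigma_1}4+\frac\beta2+\frac{M_*^2}8+O(t^2).
$$
By (4.15) and Lemma 4.2,
$$
\operatorname*{res}_{t=0}T=\frac{s_0M_*}{12}+\frac{5s_2-5s_0\gamma+4s_0\beta}{8M_*}-\frac{v_1}4
=\frac{s_0M_*}{12}-\frac5{12}D\log M_*+\frac1{12}D\log x_*.
$$
Therefore
$$
[T]=\tfrac1{12}(1-DP)-\tfrac5{24}D\log\Delta+\tfrac1{24}(1+DV_0-\tau Dx^\circ).
$$
Add the first two terms of (4.17). The constants sum to $\frac18+\frac1{12}+\frac1{24}=\frac14$, so (4.16) becomes the $D$-derivative of (4.4). Both sides of (4.4) vanish at $z=0$. This proves Proposition 4.1 and Theorem 1.1. ∎

## 5. Identification of the Verlinde and Segre series

### 5.1. A common function for the two problems

Put $k=r+1$ and $f=\log(1+X)$. In both problems we will have $V=kf$. Factor
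$$
1+X=A(1+\rho w)(1+\rho/w),
$$
so that $R=A\rho$ and $a=A(1+\rho^2)-1$. Set
$$
y=\rho^2,\qquad\Lambda=\log(1+\rho w)+\log(1+\rho/w),\qquad Q=(\Lambda,\Lambda)=-\log(1-y).
$$
Then $f=\log A+\Lambda$ and $f^\circ=2\log A-2Q$. The first equation in (1.1) reads $z=yA^{1-r}$. For either value of $\tau$,
$$
M=\mathcal N(w)e^{-k\Lambda/2},\qquad\mathcal N(w)=\frac{w(1+\rho/w)^k-w^{-1}(1+\rho w)^k}{w-w^{-1}}.
$$
The edge values of $M$ are $(1\mp r\rho)/(1\pm\rho)$, so $\Delta=(1-r^2y)/(1-y)$. With $\mu=\log M$, define
$$
\log B_3=(\Lambda,\mu)+\tfrac k2Q,\qquad
\log B_4=\tfrac12\log B_3-\mu_0-\tfrac12(\mu,\mu)+\tfrac14\log\Delta-\tfrac{k^2}8Q.\tag{5.1}
$$

*Proof of Theorem 1.2.* For the Chern series, take $\tau=0$ and the single class $\alpha$, with $\varphi=f$. The second equation in (1.1) is $a=kAy$, so $A=1/(1-ry)$ and $q=-y(1-ry)^{r-1}$. Here $m=\mu$ and $P=k(\log A-kQ)$. Write $c_i=c_i(\alpha)$. Theorem 1.1 gives
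$$
\begin{aligned}
-\log\mathcal Z={}&-c_2(\log A-kQ)+\tfrac12(c_1^2-c_1K)(\log A-rQ)\\
&+\tfrac12\chi(\mathcal O_S)(\log\Delta+2k\log A-k^2Q)-(c_1K-\tfrac12K^2)\log B_3-K^2\log B_4.
\end{aligned}
$$
Since $\frac12(c_1^2-c_1K)=\chi(\det\alpha)-\chi(\mathcal O_S)$, this is the asserted formula.

For the Verlinde series, take $\tau=1$, so that $f=x$. The canonical bundle of $S^{[n]}$ is $K_{(n)}$. By Riemann–Roch, the series is $\mathcal Z$ for
$$
\alpha_1=L+(r-1)\mathcal O,\quad\varphi^1=x,\qquad\alpha_2=K-\mathcal O,\quad\varphi^2=-x/2.
$$
Thus $U=rx$ and $g=(L-K/2)x$. Equation (1.1) gives $x_0=\log A=kQ$, so $q=-y(1-y)^{r^2-1}$. Moreover,
$$
h_0-(h,V)=P=0,\qquad V_0=k^2Q,\qquad x^\circ=2rQ,\qquad m=\mu-x/2.
$$
Substituting in Theorem 1.1 and using (5.1), we obtain
$$
\begin{aligned}
-\log\mathcal Z={}&\tfrac12(L-\tfrac12K)^2Q+\tfrac12\chi(\mathcal O_S)\big(\log\Delta+(r^2+1)Q\big)\\
&-(LK-\tfrac12K^2)\log B_3-K^2\big(\log B_4+\tfrac18Q\big).
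\end{aligned}
$$
The identity $\frac12(L-\frac12K)^2=\chi(L)-\chi(\mathcal O_S)+\frac18K^2$ gives the asserted formula.

For $r=0$ and $r=1$ we have $\mu=-\Lambda/2$ and $\mu=-Q-\Lambda$, respectively, and (5.1) gives $B_3=B_4=1$. Finally, Serre duality says that the Verlinde series is unchanged under $(L,r)\mapsto(K-L,-r)$. This substitution negates $LK-K^2/2$ and fixes the other three exponents, which proves the symmetry. ∎

### 5.2. Factorization

Assume $r\ge2$. Then $\mathcal N$ is an even Laurent polynomial of degree $r-1$, with top coefficient $-\rho^{r+1}$. Its zeros satisfy
$$
\xi^{r+1}=w^{r-1},\qquad\xi=\frac{w+\rho}{1+\rho w}.
$$
For small $\rho$, this equation has $r-1$ distinct solutions $w_i$, asymptotic to $\rho^{(r+1)/(r-1)}$ times the $(r-1)$st roots of unity. Together with their inverses, these are all the zeros. Let $\xi_i\sim\rho$ be the corresponding values of $\xi$, and write
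$$
\mathcal N(w)=N_0\prod_i(1-w_iw)(1-w_i/w),\qquad\Pi=\prod_i(1+\rho w_i),\qquad W=\prod_{i,j}(1-w_iw_j).
$$
The top coefficient and the value $\mathcal N(-\rho)=(1-y)^r$ give
$$
N_0\prod_iw_i=(-1)^r\rho^{r+1},\qquad N_0\Pi^2\prod_i\frac{\xi_i}\rho=(1-y)^r.\tag{5.2}
$$
Since $\prod_i\xi_i^{r+1}=\prod_iw_i^{r-1}$, it follows that
$$
N_0^2=(1-y)^{r(r+1)}\Pi^{-2(r+1)}.\tag{5.3}
$$
The Fourier coefficients of $\mu$ can be read from the factorization. They give
$$
\mu_0=\log N_0,\qquad(\Lambda,\mu)=-\log\Pi-\tfrac k2Q,\qquad(\mu,\mu)=-\log W+k\log\Pi+\tfrac{k^2}4Q.
$$
By (5.1) and (5.3),
$$
B_3=\Pi^{-1},\qquad B_4=W^{1/2}\,\Pi^{r/2}\,(1-r^2y)^{1/4}(1-y)^{-r^2/4}.\tag{5.4}
$$

### 5.3. Matching with the conjectured formula

*Proof of Theorem 1.3.* Put $\zeta_i=w_i/\xi_i$. Then $\zeta_i^r=w_i\xi_i$ and $\zeta_i^{r-1}=\xi_i^2$, so
$$
y=\left(\frac{\xi_i-w_i}{1-w_i\xi_i}\right)^2=\frac{\zeta_i^{r-1}(1-\zeta_i)^2}{(1-\zeta_i^r)^2}.
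$$
The $\zeta_i$ are distinct and tend to zero. They are therefore the roots in the theorem. Dividing the two identities in (5.2) and using $B_3=\Pi^{-1}$ proves (1.2).

The Möbius relation between $\xi$ and $w$ gives
$$
1-\xi_i\xi_j=\frac{(1-y)(1-w_iw_j)}{(1+\rho w_i)(1+\rho w_j)}.\tag{5.5}
$$
From this we obtain
$$
\xi_i\xi_j-w_iw_j=\frac{\rho(1-w_iw_j)(w_i+\xi_j)}{1+\rho w_i},\qquad
1-w_iw_j\xi_i\xi_j=\frac{(1-w_iw_j)(1+w_i\xi_j)}{1+\rho w_i}.
$$
Multiply these identities, divide by $\xi_i\xi_j$, and take the product over $i$. By (5.2),
$$
\prod_i(1-\zeta_i\zeta_j)(1-\zeta_i^r\zeta_j^r)=\frac{\mathcal N(-\xi_j)}{(1-y)^r}\prod_i(1-w_iw_j)^2.
$$
We have $(\xi_j-\rho)/(1-\rho\xi_j)=w_j$ and $1-\rho\xi_j=(1-y)/(1+\rho w_j)$. The definition of $\mathcal N$ and (5.5) then yield
$$
\frac{\mathcal N(-\xi_j)}{(1-y)^r}=(1+\rho w_j)^{1-r}\,\frac{1-\zeta_j^{2r}}{1-w_j^2}.
$$
Taking the product over $j$ and cancelling the factors $1-\zeta_j^{2r}$, we find
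$$
\prod_{i,j}(1-\zeta_i\zeta_j)\prod_{i\ne j}(1-\zeta_i^r\zeta_j^r)=\frac{W^2\,\Pi^{1-r}}{\prod_j(1-w_j^2)}.\tag{5.6}
$$
Finally,
$$
N_0^2\prod_j(1-w_j^2)^2=\mathcal N(1)\mathcal N(-1)=(1-r^2y)(1-y)^r.
$$
By (5.3), the square of (5.6) is therefore $W^4\Pi^{-4r}(1-y)^{r^2}/(1-r^2y)$. By (5.4),
$$
(B_4B_3^r)^8=W^4\Pi^{-4r}(1-r^2y)^2(1-y)^{-2r^2}.
$$
Comparing the two expressions proves (1.3). Algebraicity follows, since $y$ and the $\zeta_i$ are algebraic over $\mathbb Q(q)$ and Theorem 1.2 covers the remaining values of $r$. ∎
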